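\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Critical norms at type I blowup]{Critical norms at a type I singularity of the supercritical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite-time blowup for mass-supercritical nonlinear Schr\"odinger equations with algebraic nonlinearity in dimensions $d\geq2$. The equation may be focusing or defocusing, it may be energy-supercritical, and no symmetry is assumed. At every type I singularity, we show that the critical Lebesgue norm $L_x^q$ is comparable to $|\log(T-t)|^{1/q}$ and the critical Sobolev norm to $|\log(T-t)|^{1/2}$. At an arbitrary singularity, the same bounds hold up to a power of the excess over the self-similar rate. The main new estimate shows that one subcritical Lebesgue norm controls a high Sobolev norm polynomially rather than exponentially.
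\end{abstract}

\maketitle

\section{Introduction}
This paper concerns singularities of the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\begin{cases}
(i\partial_t+\Delta)u=F(u):=\pm|u|^pu,\\
u(0)=u_0\in H_x^{s}(\R^d),\quad s:=d+1,
\end{cases}
\end{equation}
where $d\geq2$ and $p>\frac4d$ is an even integer. The scaling $u(t,x)\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x)$ maps solutions to solutions. It preserves the norms of $\dot H_x^{s_c}$ and $L_x^q$, where
$$
s_c:=\tfrac d2-\tfrac2p>0\quad\text{and}\quad q:=\tfrac{dp}2>2.
$$
More generally, the Besov spaces $\dot B^{s_c}_{2,\sigma}$ and the larger Lorentz spaces $L_x^{q,\sigma}$ are critical. We are mainly interested in the energy-supercritical range $s_c>1$. It contains the quintic equation in four dimensions, for which $s_c=\frac32$ and $q=8$.

Let us fix some terminology. The problem \eqref{nls} has a unique maximal solution $u\in C_tH_x^s([0,T)\times\R^d)$, and its mass is conserved. We say that $u$ \emph{blows up} if $T<\infty$, in which case $\|u(t)\|_{\dot H_x^s}\to\infty$ as $t\to T$.

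To measure the speed of blowup, we fix an arbitrary $r\in(q,\infty)$ and set
\begin{equation}\label{def:K}
K(t):=2+\sup_{0\leq t'\leq t}(T-t')^{\alpha}\|u(t')\|_{L_x^r},\quad\alpha:=\tfrac1p-\tfrac d{2r}>0.
\end{equation}
We call the blowup \emph{type I} if $K$ is bounded on $[0,T)$, that is, if this one norm grows no faster than the self-similar rate. No derivative of $u$ enters the definition. We also write
$$
\ell(t):=\log\tfrac{2T}{T-t}.
$$

We prove the following two-sided bound.

\begin{theorem}\label{T}
There exists $C=C(d,p,r)$ with the following property. If a solution $u$ to \eqref{nls} blows up at time $T$, then for $2\leq\sigma<\infty$ and all $t\in[0,T)$,
\begin{equation}\label{main}
K(t)^{-C}\ell(t)^{\frac1\sigma}\lesssim_u\|u(t)\|_{L_x^{q,\sigma}}\lesssim\|u(t)\|_{\dot B^{s_c}_{2,\sigma}}\lesssim_uK(t)^{C}\ell(t)^{\frac1\sigma}.
\end{equation}
The implicit constants depend on $u$ only through $T$ and $\|u_0\|_{H_x^s}$.
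\end{theorem}

For type I blowup, this determines the growth of the critical norms.

\begin{corollary}[Type I blowup]\label{C:I}
If the blowup is type I, then as $t\to T$,
$$
\|u(t)\|_{L_x^q}\sim_u|\log(T-t)|^{\frac1q}\quad\text{and}\quad\|u(t)\|_{\dot H_x^{s_c}}\sim_u|\log(T-t)|^{\frac12}.
$$
Moreover, $u(t)$ is bounded in $\dot B^{s_c}_{2,\infty}$ and converges in $L_x^2$. The limit belongs to $L_x^{q,\infty}$, but not to $L_x^{q,\sigma}$ for any $\sigma<\infty$.
\end{corollary}

As the dependence on $K$ is polynomial, we also obtain a statement about all blowup solutions.

\begin{corollary}[General blowup]\label{C:II}
There exists $c=c(d,p)>0$ such that every solution to \eqref{nls} that blows up at time $T$ obeys
$$
\sup_{0\leq t'\leq t}\Bigl[\|u(t')\|_{L_x^q}+(T-t')\|u(t')\|_{L_x^\infty}^p\Bigr]\gtrsim_u|\log(T-t)|^c\quad\text{as}\quad t\to T.
$$
\end{corollary}

These results address the question of whether a singularity can form while a critical norm stays bounded. For the defocusing equation and the norm $\dot H_x^{s_c}$, concentration compactness and Morawetz inequalities rule this out in many cases; see for example \cite{KM, KV, LX, MMZ}. Our starting point is the work of Dodson, Miao, Murphy, and Zheng \cite{DMMZ}, who treated the quintic equation in four dimensions. It is now known that defocusing energy-supercritical solutions can blow up \cite{BCGS, MRRS}, and on a torus they can do so in a stable, self-similar way \cite{OAI}. Three questions therefore arise. How fast does the critical norm grow? Does the weaker norm $L_x^q$ diverge as well, as in the theorem of Escauriaza, Seregin, and \v Sver\'ak for Navier--Stokes \cite{ESS}? And what happens in the focusing case, where the Morawetz inequalities are unavailable?

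The closest earlier results that we know of assume radial symmetry. Merle and Rapha\"el \cite{MR} proved $\|u(t)\|_{L_x^q}\geq|\log(T-t)|^c$, for some $c>0$, in the focusing case with $0<s_c<1$. Bulut \cite{Bulut} obtained an iterated logarithmic lower bound on the critical Sobolev norm, along a sequence of times, for the defocusing septic equation in three dimensions. Logarithmic growth is the behavior displayed by self-similar solutions; see \cite{BMR, DS, MRS} for the focusing case. Corollary~\ref{C:I} shows that the critical norms of every type I solution grow exactly as they do in the self-similar case. Its lower bound is a Schr\"odinger counterpart of theorems of Mizoguchi and Souplet \cite{MS} for the heat equation and of Barker and Prange \cite{BP} for Navier--Stokes, both of which use parabolic smoothing.

We do not settle the three questions for arbitrary blowup. The lower bound in \eqref{main} gives no information once $K(t)$ exceeds a certain power of $\ell(t)$. In particular, we do not prove that $\dot H_x^{3/2}$ can be replaced by $L_x^8$ in the theorem of \cite{DMMZ} without a restriction on the rate. Some restriction is to be expected in a result that covers both signs and all $s_c>0$, since the focusing energy-critical equation has type II blowup solutions with bounded critical norm \cite{Schmid}.

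\subsection{Outline of the proof of Theorem~\ref{T}}
By scaling, we may take $T=1$. We fix $t_*\in[0,1)$ and abbreviate $K=K(t_*)$.

The difficulty is that the Schr\"odinger flow does not smooth. A bound in $L_x^r$ is Galilean invariant and says nothing about the frequencies present in $u$. A priori, these could be far larger than $(1-t)^{-1/2}$, and the mass near the singularity could then leave at great speed and disperse before time $t_*$. The heart of the paper is the following estimate, which excludes this scenario.

\begin{proposition}[Self-similar Sobolev bound]\label{P:sob}
There exists $H$, with $2\leq H\lesssim_uK^C$, such that
\begin{equation}\label{E:H}
\|u(t)\|_{\dot H_x^s}\leq H(1-t)^{-\frac{s-s_c}2}\quad\text{for}\quad0\leq t\leq t_*.
\end{equation}
\end{proposition}

The Strichartz estimates alone allow the $\dot H_x^s$-norm to grow by a factor of $\exp(K^C)$ on each dyadic time interval. That yields \eqref{E:H} only with $K^C$ in the \emph{exponent} of $(1-t)^{-1}$. To obtain the correct exponent, we show that the growth over one local time step is sublinear.

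\begin{proposition}[Sublinear increments]\label{P:inc}
There exist $\eta,\delta\in(0,1)$, depending only on $d,p,r$, such that the following holds. Suppose that $u\in C_tH_x^s$ solves the equation in \eqref{nls} on $I=[t_-,t_+]$, with
\begin{equation}\label{E:small}
|I|\leq1\quad\text{and}\quad\|u\|_{L_t^\infty L_x^r(I\times\R^d)}\leq\eta.
\end{equation}
Then
$$
\|u(t_+)\|_{\dot H_x^s}^2-\|u(t_-)\|_{\dot H_x^s}^2\lesssim1+\|u(t_-)\|_{\dot H_x^s}^{2-\delta}.
$$
\end{proposition}

Iterating a sublinear increment is the method of Bourgain \cite{Bo} and Staffilani \cite{St} for bounding the growth of Sobolev norms. They use the conserved $H_x^1$-norm, whereas our estimate must be independent of the mass and the energy. We estimate the flux through each frequency $N$ separately. For low $N$, the $L_x^r$-bound provides a gain. For high $N$, we divide frequency space into cubes of side $N^{1-\eps}$. Waves from distant cubes interact weakly, by Tao's bilinear restriction theorem \cite{Tao}. The contribution of neighboring cubes nearly cancels after a symmetrization of the kind used in the $I$-method \cite{CKSTT}.

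Given \eqref{E:H}, the upper bound in \eqref{main} holds because the frequency $N$ part of $u$ changes little once $1-t\ll N^{-2}$. For the lower bound, we show that at each time $t\leq t_*$ the solution concentrates mass at scale $\sqrt{1-t}$. By \eqref{E:H} and the local conservation of mass, a definite amount of mass is still found near that location at time $t_*$. As in \cite{BP, MR}, we then add up the contributions of about $\ell(t_*)$ scales.

Section~\ref{S:notation} contains notation and linear estimates. Propositions~\ref{P:inc} and~\ref{P:sob} are proved in Section~\ref{S:sob}. We establish the upper bound in Section~\ref{S:upper}, and the lower bound and the corollaries in Section~\ref{S:lower}.

\section{Notation and useful lemmas}\label{S:notation}
The notation $X\lesssim Y$ means $X\leq CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. The constant $C$ may depend on $d,p,r$ and may change from line to line. Implicit constants may also depend on $\sigma$. A subscript $u$ permits dependence on $T$ and $\|u_0\|_{H_x^s}$, and in Corollary~\ref{C:I} also on $\sup_tK(t)$.

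We define exponents $a,b,\beta$ by
$$
\tfrac2a=\tfrac qr,\quad\tfrac2b+\tfrac pr=1,\quad\beta=1-\tfrac2a=p\alpha.
$$
As $r>q\geq p$, we have $2<a,b<\infty$ and $\frac2a+\frac db=\frac d2$. Thus $(a,b)$ is a non-endpoint admissible pair. On any interval $I$, H\"older's inequality gives
\begin{equation}\label{E:holder}
\||f|^pg\|_{L_t^{a'}L_x^{b'}}\leq|I|^\beta\|f\|_{L_t^\infty L_x^r}^p\|g\|_{L_t^aL_x^b}.
\end{equation}

\subsection{Basic harmonic analysis}
We write $m(D)$ for the Fourier multiplier with symbol $m$. We call a multiplier \emph{harmless} if its convolution kernel has $L_x^1$-norm $O(1)$.

Fix a smooth, radial, nonincreasing $\varphi$ that equals $1$ on $\{|\xi|\leq1\}$ and vanishes on $\{|\xi|\geq2\}$. For $M>0$, let $P_{\leq M}=\varphi(D/M)$, $P_{>M}=1-P_{\leq M}$, and $P_M=P_{\leq M}-P_{\leq M/2}$. We write $f_M=P_Mf$, and similarly $f_{\leq M}$ and $f_{>M}$. Sums and suprema over frequencies run over $2^\Z$.

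The norm $\|f\|_{\dot B^{s_c}_{2,\sigma}}$ is the $\ell^\sigma$-norm of $N^{s_c}\|f_N\|_{L_x^2}$. With $f^*$ the decreasing rearrangement of $|f|$, the norm $\|f\|_{L_x^{q,\sigma}}$ is the $L^\sigma(\frac{dy}y)$-norm of $y^{1/q}f^*(y)$. Real interpolation of Sobolev embeddings gives $\dot B^{s_c}_{2,\sigma}\subset L_x^{q,\sigma}$ for $2\leq\sigma\leq\infty$. This is the middle inequality in \eqref{main}.

We use Bernstein's inequalities freely. The fractional product rule \cite{CW, KP} gives
\begin{equation}\label{E:product}
\||\nabla|^sF(f)\|_{L_x^{b'}}\lesssim\|f\|_{L_x^r}^p\||\nabla|^sf\|_{L_x^b},\quad\|F(f)\|_{\dot H_x^s}\lesssim\|f\|_{L_x^\infty}^p\|f\|_{\dot H_x^s}.
\end{equation}

The next lemma adds up the mass at different scales.

\begin{lemma}[Summation over scales]\label{L:sum}
Let $R>0$, $\rho_j=2^{-j}R$, and $x_0,\dots,x_J\in\R^d$. For $2\leq\sigma<\infty$,
$$
\sum_{j=0}^J\rho_j^{-2s_c}\int_{\R^d}e^{-|x-x_j|/\rho_j}|f(x)|^2\,dx\lesssim(J+1)^{1-\frac2\sigma}\|f\|_{L_x^{q,\sigma}}^2,
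$$
uniformly in $R$ and the points $x_j$.
\end{lemma}

\begin{proof}
We first replace the exponentials by the indicator functions of $B_j=B(x_j,\rho_j)$. Let $\Theta=\sum_j\rho_j^{-2s_c}1_{B_j}$. Off the set $\bigcup_{i>j}B_i$, whose measure is at most $|B_j|$, we have $\Theta\lesssim\rho_j^{-2s_c}$. In addition, $\Theta$ vanishes outside a set of measure $2|B_0|$. As $\frac{2s_c}d=1-\frac2q$, it follows that
$$
\Theta^*(y)\lesssim(y+|B_J|)^{\frac2q-1}\,1_{\{y\leq2|B_0|\}}.
$$
By the rearrangement inequality and H\"older's inequality,
$$
\int\Theta|f|^2\,dx\lesssim\|f\|_{L_x^{q,\infty}}^2+\int_{|B_J|}^{2|B_0|}\bigl[y^{\frac1q}f^*(y)\bigr]^2\,\tfrac{dy}y\lesssim(J+1)^{1-\frac2\sigma}\|f\|_{L_x^{q,\sigma}}^2.
$$
To conclude, we use $e^{-|x|}\leq\sum_{l\geq1}e^{1-l}1_{\{|x|\leq l\}}$ and apply this bound with $lR$ in place of $R$.
\end{proof}

\subsection{Strichartz estimates}
We use the standard Strichartz estimates \cite{KT}: if $(i\partial_t+\Delta)w=G$ on $I=[t_-,t_+]$, then
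$$
\|w\|_{L_t^\infty L_x^2}+\|w\|_{L_t^aL_x^b}\lesssim\|w(t_-)\|_{L_x^2}+\|G\|_{L_t^{a'}L_x^{b'}}.
$$
We need two refinements. For the first, fix a smooth real function $\chi$ supported in $[-1,1]^d$ with $\sum_{k\in\Z^d}\chi(\cdot-k)=1$. Given $W>0$, set $\Pi_k=\chi(D/W-k)$.

\begin{lemma}[Square sums over cubes]\label{L:square}
If $(i\partial_t+\Delta)w=G$ on $I=[t_-,t_+]$ and $|I|\leq1$, then, uniformly in $W$,
$$
\Bigl(\sum_k\|\Pi_kw\|_{L_t^2L_x^b}^2\Bigr)^{\frac12}\lesssim\|w(t_-)\|_{L_x^2}+\|G\|_{L_t^{a'}L_x^{b'}}.
$$
\end{lemma}

\begin{proof}
Let $Y=\ell^2(\Z^d;L_x^b)$. By H\"older in time, Strichartz, and Plancherel, the map $f\mapsto(\Pi_ke^{it\Delta}f)_k$ is bounded from $L_x^2$ to $L_t^2(I;Y)$. Composing with the dual Strichartz estimate, we see that
$$
G\mapsto\Bigl(\int_I\Pi_ke^{i(t-t')\Delta}G(t')\,dt'\Bigr)_k
$$
is bounded from $L_t^{a'}L_x^{b'}$ to $L_t^2(I;Y)$. As $a'<2$, the Christ--Kiselev lemma \cite{CK} allows us to restrict the integral to $t'<t$.
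\end{proof}

The second refinement rests on Tao's bilinear restriction theorem \cite[Theorem~1.1]{Tao}. After a Galilean transformation, a rotation, and a rescaling, it reads as follows. Suppose that $\widehat f_i$ is supported in $B(\xi_i,\frac L{10})$ for $i=1,2$, where $L=|\xi_1-\xi_2|$. Then
\begin{equation}\label{E:tao}
\|e^{it\Delta}f_1\,e^{it\Delta}f_2\|_{L_{t,x}^\rho(\R\times\R^d)}\lesssim_\rho L^{d-\frac{d+2}\rho}\|f_1\|_{L_x^2}\|f_2\|_{L_x^2}\quad\text{for}\quad\rho>\tfrac{d+3}{d+1}.
\end{equation}

\begin{lemma}[Bilinear gain]\label{L:bilinear}
There exists $\delta_0>0$ such that, for $f_1,f_2$ as above and $|I|\leq1$,
$$
\|e^{it\Delta}f_1\,e^{it\Delta}f_2\|_{L_t^1L_x^{b/2}(I\times\R^d)}\lesssim L^{-\delta_0}\|f_1\|_{L_x^2}\|f_2\|_{L_x^2}.
$$
\end{lemma}

\begin{proof}
Fix $\frac{d+3}{d+1}<\rho<\frac{d+2}d$, so that the power of $L$ in \eqref{E:tao} is negative. For small $\theta>0$, define $\tilde b$ by $\frac2b=\frac\theta\rho+(1-\theta)\frac2{\tilde b}$. Then $\tilde b$ is close to $b$, and so it belongs to an admissible pair $(\tilde a,\tilde b)$ with $\tilde a>2$. As $|I|\leq1$, \eqref{E:tao} bounds the product in $L_t^1L_x^\rho$, and Strichartz bounds it in $L_t^1L_x^{\tilde b/2}$. The claim follows from H\"older's inequality.
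\end{proof}

\section{Long-time Sobolev estimates}\label{S:sob}

\subsection{Sublinear increments}
In this subsection we assume \eqref{E:small}, and space-time norms are over $I\times\R^d$ unless another interval is indicated. We write
$$
w=|\nabla|^su\quad\text{and}\quad h=\|w(t_-)\|_{L_x^2}.
$$
The Strichartz norms of $w$ are finite, because $F(u)\in L_t^1H_x^s$. If $\eta$ is small enough, then Strichartz, \eqref{E:product}, and H\"older in time give
\begin{equation}\label{E:local}
\|w\|_{L_t^\infty L_x^2}+\|w\|_{L_t^aL_x^b}+\||\nabla|^sF(u)\|_{L_t^{a'}L_x^{b'}}\lesssim h.
\end{equation}

We begin by transferring Lemma~\ref{L:bilinear} to $w$.

\begin{lemma}\label{L:transfer}
There exists $\delta_1>0$ with the following property. For $i=1,2$, let $A_i$ be a harmless multiplier with symbol supported in $B(\xi_i,\frac L{10})$, where $L=|\xi_1-\xi_2|\geq1$. Then
$$
\|A_1w\,A_2w\|_{L_t^1L_x^{b/2}}\lesssim L^{-\delta_1}h^2.
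$$
\end{lemma}

\begin{proof}
Divide $I$ into $\nu$ intervals $I'$ of equal length. On each of them, let $z$ be the free solution that agrees with $w$ at the left endpoint. Strichartz and \eqref{E:product} give
$$
\|w-z\|_{L_t^aL_x^b(I')}\lesssim\nu^{-\beta}\|w\|_{L_t^aL_x^b(I')}.
$$
Hence, by H\"older's inequality,
$$
\|A_1w\,A_2w-A_1z\,A_2z\|_{L_t^1L_x^{b/2}(I')}\lesssim\nu^{-2\beta}\|w\|_{L_t^aL_x^b(I')}^2.
$$
By \eqref{E:local}, we have $\sum_{I'}\|w\|_{L_t^aL_x^b(I')}^2\lesssim\nu^{1-2/a}h^2=\nu^\beta h^2$. Applying Lemma~\ref{L:bilinear} to $A_1z\,A_2z$ on each $I'$, we obtain
$$
\|A_1w\,A_2w\|_{L_t^1L_x^{b/2}}\lesssim(\nu L^{-\delta_0}+\nu^{-\beta})h^2.
$$
Now choose $\nu=\lceil L^{\delta_0/2}\rceil$.
\end{proof}

Let $m_N$ be the symbol of $|\nabla|^{2s}P_N$. The equation gives
\begin{equation}\label{E:flux}
\|w(t_+)\|_{L_x^2}^2-h^2=2\sum_N\Phi_N,\quad\Phi_N:=\Im\iint_{I\times\R^d}F(u)\,\overline{m_N(D)u}\,dx\,dt.
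\end{equation}
By \eqref{E:local}, $|\Phi_N|\lesssim h^2$. We improve this bound in two ways.

\begin{lemma}[Low frequencies]\label{L:low}
For all $N$, we have $|\Phi_N|\lesssim h^{2-\frac pr}N^{\frac pr(s+\frac dr)}$.
\end{lemma}

\begin{proof}
By \eqref{E:local}, $|\Phi_N|\lesssim hN^s\|u_N\|_{L_t^\infty L_x^b}$. Bernstein and \eqref{E:small} give
$$
\|u_N\|_{L_x^b}\leq\|u_N\|_{L_x^2}^{1-\frac pr}\|u_N\|_{L_x^\infty}^{\frac pr}\lesssim(hN^{-s})^{1-\frac pr}N^{\frac dr\cdot\frac pr}.\qedhere
$$
\end{proof}

\begin{lemma}[High frequencies]\label{L:high}
There exists $\eps>0$ such that $|\Phi_N|\lesssim N^{-\eps}h^2$ for $N\geq1$.
\end{lemma}

\begin{proof}
The sign of $F$ plays no role, so we take it to be $+$. We choose $\eps\in(0,\frac12)$ in Step 2, and we may assume that $N$ is large depending on $\eps$. Set
$$
W=N^{1-\eps},\quad M=N^{1+\eps},\quad v=u_{\leq M},\quad v_k=\Pi_kv.
$$
Only $O(N^{2d\eps})$ of the $v_k$ are nonzero, and $\|v_k\|_{L_t^\infty L_x^r}\lesssim1$. Call $k\in\Z^d$ \emph{low} if $|k|_\infty\leq1$, and \emph{high} otherwise. For high $k$, we may write
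\begin{equation}\label{E:vk}
v_k=(W|k|)^{-s}B_k\Pi_kw,\quad\text{with $B_k$ harmless}.
\end{equation}
The multiplier $N^{-2s}m_N(D)$ is harmless as well.

\textbf{Step 1.} We replace $u$ by $v$. Note that $m_N(D)u=m_N(D)v$. By \eqref{E:holder} and \eqref{E:local},
$$
\|F(u)-F(v)\|_{L_t^{a'}L_x^{b'}}\|m_N(D)u\|_{L_t^aL_x^b}\lesssim M^{-s}h\cdot N^sh\leq N^{-\eps}h^2.
$$
Let $n=p+2$. For $\mathbf k=(k_1,\dots,k_n)$, define
$$
\Lambda(\mathbf k)=\iint_{I\times\R^d}v_{k_1}\overline{v_{k_2}}\cdots v_{k_{n-1}}\overline{v_{k_n}}\,dx\,dt.
$$
Define $\Lambda^*(\mathbf k)$ in the same way, with $m_N(D)v_{k_n}$ in place of $v_{k_n}$. It remains to bound $\Im\sum_{\mathbf k}\Lambda^*(\mathbf k)$.

\textbf{Step 2.} Call $\mathbf k$ \emph{separated} if it has two high entries with $|k_i-k_j|\geq10\sqrt d$. For such $\mathbf k$, we estimate the two corresponding factors by \eqref{E:vk} and Lemma~\ref{L:transfer}, with $L=W|k_i-k_j|$. We place the other $p$ factors in $L_t^\infty L_x^r$. This gives
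$$
\sum_{\mathbf k\text{ separated}}|\Lambda^*(\mathbf k)|\lesssim N^{2dn\eps}\,N^{2s}W^{-2s-\delta_1}h^2\lesssim N^{-\eps}h^2,
$$
provided $\eps$ is small enough in terms of $d,p,\delta_1$.

\textbf{Step 3.} We turn to the remaining tuples. Call $k$ \emph{active} if the cube $W(k+[-1,1]^d)$ meets the support of $m_N$. In that case $|k|\sim N/W\gg1$. Let $\mathcal C$ be the set of tuples that are not separated, have an active entry, and satisfy
\begin{equation}\label{E:sum}
|k_1-k_2+\cdots+k_{n-1}-k_n|_\infty\leq n.
\end{equation}
By considering Fourier supports, we see that every non-separated tuple with $\Lambda^*(\mathbf k)\neq0$ belongs to $\mathcal C$.

Let $\mathbf k\in\mathcal C$ have an active entry $k$. Every high entry equals $k+O(1)$, and every low entry is $O(1)$. As $|k|\gg1$, \eqref{E:sum} forces the number of high entries in odd positions to equal the number in even positions. Moreover, $m_N(Wk_j)=0$ for low $k_j$, and $|\nabla m_N|\lesssim N^{2s-1}$. Hence
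\begin{equation}\label{E:cancel}
\Bigl|\sum_{j=1}^n(-1)^jm_N(Wk_j)\Bigr|\lesssim N^{2s-1}W\quad\text{for}\quad\mathbf k\in\mathcal C.
\end{equation}

In particular, each $\mathbf k\in\mathcal C$ has at least two high entries. We place two such factors in $L_t^2L_x^b$ and the others in $L_t^\infty L_x^r$. A given high index occurs in only $O(1)$ tuples of $\mathcal C$. Thus \eqref{E:vk}, Lemma~\ref{L:square}, and \eqref{E:local} give
\begin{equation}\label{E:cluster}
\sum_{\mathcal C}|\Lambda(\mathbf k)|\lesssim\sum_{|k|\sim N/W}\|v_k\|_{L_t^2L_x^b}^2\lesssim N^{-2s}h^2.
\end{equation}
On the Fourier support of $v_k$, the operator $m_N(D)-m_N(Wk)$ agrees with $N^{2s-1}W$ times a harmless multiplier. The same argument therefore gives
\begin{equation}\label{E:freeze}
\sum_{\mathcal C}\bigl|\Lambda^*(\mathbf k)-m_N(Wk_n)\Lambda(\mathbf k)\bigr|\lesssim\tfrac WNh^2=N^{-\eps}h^2.
\end{equation}

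\textbf{Step 4.} Finally, we symmetrize. Permuting the even positions preserves both $\mathcal C$ and $\Lambda$. Exchanging $k_{2j-1}$ with $k_{2j}$ for all $j$ preserves $\mathcal C$ and conjugates $\Lambda$. As $m_N$ is real, it follows that
$$
\Im\sum_{\mathcal C}m_N(Wk_n)\Lambda(\mathbf k)=\tfrac1n\Im\sum_{\mathcal C}\Bigl[\sum_{j=1}^n(-1)^jm_N(Wk_j)\Bigr]\Lambda(\mathbf k).
$$
By \eqref{E:cancel} and \eqref{E:cluster}, this is $O(N^{-\eps}h^2)$. Together with \eqref{E:freeze} and Steps 1 and 2, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:inc}]
For $h\leq1$, the claim follows from \eqref{E:local}. For $h>1$, define $N_0$ by $N_0^{s+d/r}=h^{1/2}$. In \eqref{E:flux}, we use Lemma~\ref{L:low} for $N\leq N_0$ and Lemma~\ref{L:high} for $N>N_0$. This gives
$$
\sum_N|\Phi_N|\lesssim h^{2-\frac p{2r}}+N_0^{-\eps}h^2\lesssim h^{2-\delta}
$$
for some $\delta\in(0,1)$.
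\end{proof}

\subsection{Iteration}
We first remove the smallness assumption.

\begin{corollary}[Polynomial growth]\label{C:poly}
Suppose that $u\in C_tH_x^s$ solves the equation in \eqref{nls} on $I=[0,t_+]$, where $t_+\leq1$. If $\|u\|_{L_t^\infty L_x^r(I\times\R^d)}\leq A$ for some $A\geq1$, then
$$
\|u(t)\|_{\dot H_x^s}^\delta\leq\|u(0)\|_{\dot H_x^s}^\delta+CA^C\quad\text{for all}\quad t\in I.
$$
\end{corollary}

\begin{proof}
Rescaling by $\lambda$ multiplies the $L_x^r$-norm by $\lambda^{2\alpha}$ and the $\dot H_x^s$-norm by $\lambda^{s-s_c}$. We take $\lambda^{2\alpha}=\eta/A$. The rescaled solution $\tilde u$ lives on a union of $O(\lambda^{-2})$ intervals on which \eqref{E:small} holds. Let $y=1+\|\tilde u\|_{\dot H_x^s}^2$. On each such interval, Proposition~\ref{P:inc} gives $y(t_+)\leq y(t_-)+Cy(t_-)^{1-\delta/2}$. By concavity,
$$
y(t_+)^{\delta/2}\leq y(t_-)^{\delta/2}+C.
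$$
Summing, we get $\|\tilde u(t)\|_{\dot H_x^s}^\delta\leq\|\tilde u(0)\|_{\dot H_x^s}^\delta+C\lambda^{-2}$. Undoing the scaling proves the claim.
\end{proof}

We now return to the blowup solution, with $T=1$. For the rest of the paper, we set
$$
\lambda_j=2^{-j},\quad t_j=1-\lambda_j^2,\quad I_j=[t_j,t_{j+1}]\cap[0,t_*].
$$
We define $J\geq0$ by $t_J\leq t_*<t_{J+1}$, so that $J+1\sim\ell(t_*)$. The rescaled solutions
\begin{equation}\label{E:uj}
u^j(t,x)=\lambda_j^{2/p}u(t_j+\lambda_j^2t,\lambda_jx)
\end{equation}
are defined for $0\leq t<1$, and each of them blows up at time $1$.

\begin{proof}[Proof of Proposition~\ref{P:sob}]
Let $0\leq j\leq J$. In the variables of \eqref{E:uj}, the interval $I_j$ becomes a subinterval of $[0,\frac34]$. On it, \eqref{def:K} gives $\|u^j\|_{L_x^r}\leq4^\alpha K$. Let $g_j=\|u^j(0)\|_{\dot H_x^s}^\delta$. Corollary~\ref{C:poly} yields
\begin{equation}\label{E:step}
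\bigl[\lambda_j^{s-s_c}\|u(t)\|_{\dot H_x^s}\bigr]^\delta\leq g_j+CK^C\quad\text{for}\quad t\in I_j.
\end{equation}
For $j<J$, we take $t=t_{j+1}$ and find
$$
g_{j+1}\leq2^{-\delta(s-s_c)}(g_j+CK^C).
$$
As $s>s_c$, this implies $g_j\leq g_0+CK^C$ for all $j\leq J$. Inserting this into \eqref{E:step} proves \eqref{E:H}.
\end{proof}

\section{The upper bound}\label{S:upper}

\begin{proposition}[Critical Besov bound]\label{P:besov}
With $H$ as in Proposition~\ref{P:sob},
$$
X:=\sup_NN^{s_c}\|u_N\|_{L_t^\infty L_x^2([0,t_*]\times\R^d)}\lesssim\|u_0\|_{L_x^2}+K^CH.
$$
\end{proposition}

\begin{proof}
Note that $X$ is finite, as $u\in C_tH_x^s$. Let $\gamma=\min\{\frac2a,\frac{s_c}2\}$. By Bernstein, H\"older in time, and \eqref{E:H},
\begin{align}
\|u_M\|_{L_t^aL_x^b(I_j)}&\lesssim(M\lambda_j)^{\frac2a}M^{-s_c}\min\bigl\{X,\,H(M\lambda_j)^{-(s-s_c)}\bigr\}\nonumber\\
&\lesssim(X+H)(M\lambda_j)^\gamma M^{-s_c},\label{E:uM}
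\end{align}
where we used $\frac2a<1<s-s_c$.

Conservation of mass controls the frequencies $N\leq1$. Let $N>1$, and let $\kappa<1$ be a dyadic number to be chosen. Define $j_0$ by $\lambda_{j_0}=\kappa/N$. For $t\leq\min\{t_{j_0},t_*\}$, \eqref{E:H} gives
$$
N^{s_c}\|u_N(t)\|_{L_x^2}\lesssim\kappa^{-s}H.
$$
For later times we use Strichartz. As $F$ is a polynomial in $u$ and $\bar u$, we have $P_NF(u_{\leq cN})=0$ for a small dyadic $c=c(p)$. Moreover, $|I_j|^\beta\|u\|_{L_t^\infty L_x^r(I_j)}^p\lesssim K^p$ by \eqref{def:K}. Applying \eqref{E:holder} to $F(u)-F(u_{\leq cN})$, and then using \eqref{E:uM}, we find
$$
\sum_{j\geq j_0}\|P_NF(u)\|_{L_t^{a'}L_x^{b'}(I_j)}\lesssim K^p\sum_{j\geq j_0}\sum_{M>cN}\|u_M\|_{L_t^aL_x^b(I_j)}\lesssim K^p\kappa^\gamma(X+H)N^{-s_c}.
$$
Altogether,
$$
X\lesssim\|u_0\|_{L_x^2}+\kappa^{-s}H+K^p\kappa^\gamma(X+H).
$$
Taking $\kappa^\gamma$ to be a small multiple of $K^{-p}$ allows us to absorb $X$.
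\end{proof}

We can now prove the last inequality in \eqref{main}. By conservation of mass, Proposition~\ref{P:besov}, and \eqref{E:H},
$$
N^{s_c}\|u_N(t_*)\|_{L_x^2}\lesssim_uK^C\min\bigl\{N^{s_c},\,1,\,(N\lambda_J)^{-(s-s_c)}\bigr\}.
$$
Taking the $\ell^\sigma$-norm in $N$ gives $\|u(t_*)\|_{\dot B^{s_c}_{2,\sigma}}\lesssim_uK^C(J+1)^{1/\sigma}$, as required.

\section{The lower bound}\label{S:lower}

\subsection{Concentration and persistence of mass}
We will apply the next two lemmas to the rescaled solutions \eqref{E:uj}.

\begin{lemma}[Concentration]\label{L:conc}
Let $U$ be a solution to \eqref{nls} that blows up at time $1$. If $\|U(0)\|_{\dot H_x^s}\leq H$ for some $H\geq2$, then there exists $x_0\in\R^d$ such that
$$
\|U(0)\|_{L_x^2(B(x_0,1))}\geq H^{-C}.
$$
\end{lemma}

\begin{proof}
Let $M\geq1$ and $|t|\leq1$. The kernel of $e^{it\Delta}P_{\leq M}$ has $L_x^1$-norm $O((1+|t|M^2)^{d/2})=O(M^d)$. As $s=d+1$, we also have
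\begin{equation}\label{E:tail}
\|f_{>M}\|_{L_x^\infty}\lesssim M^{-\frac d2-1}\|f\|_{\dot H_x^s}.
\end{equation}
Take $M=C_0H^2$ with $C_0$ large, and set $\theta=M^{-(d+1)/2}$. We claim that
\begin{equation}\label{E:Linfty}
\|U(0)\|_{L_x^\infty}>\theta^{p+1}.
\end{equation}

Suppose otherwise. As long as $|U|\leq\theta$ on $[0,t]\times\R^d$, the second estimate in \eqref{E:product} and Gronwall's inequality give $\|U(t)\|_{\dot H_x^s}\lesssim H$. We estimate $U_{\leq M}$ by the Duhamel formula and $U_{>M}$ by \eqref{E:tail}. As $p\geq2$, we obtain
$$
\|U(t)\|_{L_x^\infty}\lesssim M^d\theta^{p+1}+HM^{-\frac12}\theta\leq\bigl(M^{-1}+C_0^{-\frac12}\bigr)\theta.
$$
For large $C_0$, a continuity argument now shows that $|U|\leq\theta$ on $[0,1)\times\R^d$. Then $U$ is bounded in $\dot H_x^s$, which contradicts the blowup. This proves \eqref{E:Linfty}.

For any $M'\geq1$, Cauchy--Schwarz on unit cubes and \eqref{E:tail} give
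$$
\|U(0)\|_{L_x^\infty}\lesssim(M')^{\frac d2}\sup_{x}\|U(0)\|_{L_x^2(B(x,1))}+H(M')^{-\frac d2-1}.
$$
The lemma follows from \eqref{E:Linfty} on taking $M'$ to be a large power of $H$.
\end{proof}

\begin{lemma}[Persistence]\label{L:persist}
Let $U$ be a nonzero solution to \eqref{nls} on $[0,\tau]$, where $\tau<1$. Suppose that $\|U(t)\|_{\dot H_x^s}\leq H(1-t)^{-s/2}$ on this interval. For $x_0\in\R^d$ and $R\geq1$, let $\omega(x)=e^{-|x-x_0|/R}$. Then
$$
\|\omega U(0)\|_{L_x^2}\lesssim\|\omega U(\tau)\|_{L_x^2}+HR^{-s}.
$$
\end{lemma}

\begin{proof}
Let $m(t)=\|\omega U(t)\|_{L_x^2}$, which is positive by conservation of mass. From $\partial_t|U|^2=-2\nabla\cdot\Im(\bar U\nabla U)$ and $|\nabla\omega|\leq\omega/R$, we get
$$
|m'|\leq\tfrac2R\|\omega\nabla U\|_{L_x^2}.
$$
On a cube $Q$ of side $R$, the Gagliardo--Nirenberg inequality reads
$$
\|\nabla U\|_{L_x^2(Q)}\lesssim\|U\|_{L_x^2(Q)}^{1-\frac1s}\|\nabla^sU\|_{L_x^2(Q)}^{\frac1s}+R^{-1}\|U\|_{L_x^2(Q)}.
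$$
On $Q$, the weight $\omega$ is comparable to a constant that is at most $1$. We multiply by this constant, square, and sum over a tiling of $\R^d$. By H\"older's inequality,
$$
\|\omega\nabla U\|_{L_x^2}\lesssim m^{1-\frac1s}\|U\|_{\dot H_x^s}^{\frac1s}+R^{-1}m.
$$
Thus $y=m^{1/s}$ obeys $|y'|\lesssim R^{-1}H^{1/s}(1-t)^{-1/2}+y$. As $(1-t)^{-1/2}$ is integrable, Gronwall's inequality gives $y(0)\lesssim y(\tau)+R^{-1}H^{1/s}$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{T}]
Only the first inequality in \eqref{main} remains. Let $0\leq j\leq J$ and $\tau_j=\lambda_j^{-2}(t_*-t_j)$. By \eqref{E:H},
$$
\|u^j(t)\|_{\dot H_x^s}\leq H(1-t)^{-\frac{s-s_c}2}\leq H(1-t)^{-\frac s2}\quad\text{for}\quad0\leq t\leq\tau_j.
$$
We apply Lemma~\ref{L:conc} to $u^j$. We then apply Lemma~\ref{L:persist} at the resulting point, taking $R$ to be a large fixed power of $H$. This shows that $\|\omega u^j(\tau_j)\|_{L_x^2}\geq H^{-C}$. Returning to the original variables and using $\omega^2\leq\omega$, we obtain points $x_j\in\R^d$ such that
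\begin{equation}\label{E:trace}
(R\lambda_j)^{-2s_c}\int_{\R^d}e^{-|x-x_j|/(R\lambda_j)}|u(t_*,x)|^2\,dx\geq H^{-C}\quad\text{for}\quad0\leq j\leq J.
\end{equation}
Summing in $j$ and applying Lemma~\ref{L:sum}, we get
$$
(J+1)H^{-C}\lesssim(J+1)^{1-\frac2\sigma}\|u(t_*)\|_{L_x^{q,\sigma}}^2.
$$
As $H\lesssim_uK^C$ and $J+1\sim\ell(t_*)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:I}]
The two rates are the cases $\sigma=q$ and $\sigma=2$ of \eqref{main}. As $K$ is bounded, we may take $H$ independent of $t_*$. Proposition~\ref{P:besov} then bounds $u$ in $\dot B^{s_c}_{2,\infty}$ on $[0,1)$.

Next, we use \eqref{E:holder}, together with \eqref{E:uM} for $M>1$ and Bernstein and conservation of mass for $u_{\leq1}$. This gives
$$
\|F(u)\|_{L_t^{a'}L_x^{b'}([t_j,t_{j+1}])}\lesssim_u\lambda_j^\gamma,
$$
which is summable in $j$. By Strichartz, $u(t)$ converges in $L_x^2$ to some $u^*$ as $t\to1$. The limit lies in $\dot B^{s_c}_{2,\infty}\subset L_x^{q,\infty}$.

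The radius $R$ and the points $x_j$ in \eqref{E:trace} are now independent of $t_*$. Letting $t_*\to1$, we see that $u^*$ satisfies \eqref{E:trace} for every $j\geq0$. By Lemma~\ref{L:sum}, $u^*\notin L_x^{q,\sigma}$ for $2\leq\sigma<\infty$. The spaces with $\sigma<2$ are smaller, so the same holds for them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:II}]
Let $A(t)$ be $2$ plus the supremum in the statement. We take $r=2q$, so that $\alpha=\frac1{2p}$. As $\|u\|_{L_x^{2q}}^2\leq\|u\|_{L_x^q}\|u\|_{L_x^\infty}$, we have $K(t)\lesssim A(t)$. Theorem~\ref{T} with $\sigma=q$ now gives $A(t)\gtrsim_uA(t)^{-C}\ell(t)^{1/q}$, which implies the claim.
\end{proof}

\end{document}
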